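\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\title{Finite time blow-up for the Peskin problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the 2D Peskin problem for a closed Hookean string in a Stokes fluid. Chen and Nguyen proved local and global well-posedness in the critical space $\dot B^1_{\infty,\infty}$ under smallness assumptions. We show that these assumptions cannot be removed, because global regularity fails: there are smooth well-stretched initial data whose solutions blow up in finite time. The singularity is asymptotically self-similar. The tension vanishes at one material point and the curvature becomes unbounded, while the string stays embedded. Blow-up data approximate every smooth well-stretched curve, including the equilibrium circle, in $H^{3/2}$ and hence in $\dot B^1_{\infty,\infty}$.
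\end{abstract}

\section{Introduction and main results}

An elastic body immersed in a viscous fluid drives the flow that carries it. The simplest model of this interaction comes from Peskin's immersed boundary method \cite{P}: a closed Hookean string in a two dimensional Stokes fluid. Its energy decreases, the enclosed area is conserved, and its equation is parabolic. We prove that smooth solutions can nevertheless become singular in finite time.

Let $X(t,s)\in\R^2$ be the position of the material point $s\in\T=\R/2\pi\mathbb Z$, and write $X'=\partial_sX$. The tension is $|X'|$, and the motion is governed by
\begin{equation}\label{peskin}
\partial_tX(s)=\int_\T\mathbf G(X(s)-X(s'))X''(s')\,ds',\qquad
\mathbf G(x)=\frac1{4\pi}\Big(-\log|x|\,\mathrm{Id}+\frac{x\otimes x}{|x|^2}\Big).
\end{equation}
A configuration is \emph{well-stretched} if
\[
\kappa(X)=\sup_{s\ne s'}\frac{|s-s'|_\T}{|X(s)-X(s')|}<\infty .
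\]

Lin and Tong \cite{LT} and Mori, Rodenberg and Spirn \cite{MRS} proved local well-posedness in subcritical spaces, and global existence near the uniformly parametrized circles. A blow-up criterion is also given in \cite{MRS}. At critical regularity, Garc\'ia-Ju\'arez, Mori and Strain \cite{GMS} treated data near a circle in the Wiener algebra. Chen and Nguyen \cite{CN} reached $\dot B^1_{\infty,\infty}$. They obtained a solution on $[0,T]$ when a version of this norm, localized to the times $t\le T$, is small, and a global solution when the data are close to an equilibrium in this norm. Both thresholds depend on the well-stretched constant. Critical results for general tension laws are due to Cameron and Strain \cite{CS}, Garc\'ia-Ju\'arez and Haziot \cite{GH}, and Chen, Hu and Nguyen \cite{CHN}. See \cite{GHKMZ} for the problem in three dimensions.

For large data, Tong \cite{Tong} constructed global solutions for a straight string that deforms tangentially. Tong and Wei \cite{TW} proved global regularity for \eqref{peskin}, with no restriction on the size of the stretching, under the geometric condition
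\[
\Big|\arg\frac{X_0'(s)X_0'(s')}{(X_0(s)-X_0(s'))^2}\Big|<\frac\pi4 ,
\]
where $\R^2$ is identified with $\C$. To our knowledge, it has remained open whether all smooth well-stretched data give global solutions. We answer this question in the negative.

The mechanism can be seen in a heuristic model. Let $n$ be large and even, and take $X=(A(t)s^{n+1},B(t)s)$. This curve consists of a short vertical segment $|s|<s_*$, with $s_*^n\approx B/A$, and two almost horizontal arms. At the origin the arms generate the strain $\operatorname{diag}(S,-S)$, where
\[
S\approx\frac1{2\pi}\int_{s_*}^\infty\frac{|X'|^2}{|X|^2}\,ds\asymp\frac{n^2}{s_*}.
\]
Thus $n\dot s_*/s_*\approx-2S$. The two corners move through the material towards each other with speed of order $n$, whereas the parabolic smoothing spreads with speed of order one. So the corners should collide. The idea that a nonlocal velocity is dominated by a linear strain coming from larger scales goes back to Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{E}. Blow-up profiles indexed by an order of vanishing are familiar from other equations, see for instance \cite{CGM}.

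The main difficulty is that, on the vertical segment, the term $s^{n+1}$ is exponentially smaller than the errors of this model. We therefore construct a self-similar profile as a holomorphic function on the union of a disk and two thin sectors. On the boundary of the disk this term is large enough to be seen, and following its phase along that circle selects the blow-up exponent. We then glue the profile into a closed curve, removing finitely many unstable directions by Brouwer's theorem. This last step follows a known strategy, see \cite{MRRS,D,SWZZ}.

The rest of this section contains the reformulation of the equation and the statements. Section 2 collects preliminary facts. The nonlocal term is estimated in Section 3, and the fixed point map for the profile is studied in Section 4. The main theorems are proved in Section 5.

\subsection{Formulation}
We allow any period $2L$. As in \cite{TW}, an integration by parts turns \eqref{peskin} into
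\begin{equation}\label{complex}
\partial_tX(s)=\frac1{8\pi}\,\mathrm{p.v.}\!\int_{-L}^{L}\Big(\frac{X'(s+h)^2}{P}+\frac{\overline{X'(s+h)}^2P}{\bar P^2}\Big)dh,
\qquad P=X(s+h)-X(s).
\end{equation}
This equation is invariant under $X\mapsto AX(t/\epsilon,s/\epsilon)+B$, for $A,B\in\C$, $A\ne0$, $\epsilon>0$. Put
\[
X'=e^w,\qquad a=\frac{hX'(s+h)}P,\qquad b=\frac{hX'(s)}P .
\]
Differentiating \eqref{complex} in $s$ gives a Hadamard finite part integral:
\begin{equation}\label{eqw}
\partial_tw=\frac1{4\pi}\cS[w],\qquad
\cS[w](s)=\mathrm{f.p.}\!\int_{-L}^L\Big(\frac{a^2-\bar a^2}2+\frac{\bar a^2\bar b}{b}\Big)\frac{dh}{h^2}.
\end{equation}
The finite part integral of $ab/h^2=-\partial_h(X'(s)/P)$ vanishes. Hence
\begin{equation}\label{eqQ}
\begin{gathered}
\cS[w](s)=\mathrm{p.v.}\!\int_{-L}^L\big(w(s+h)-w(s)+Q[w]\big)\frac{dh}{h^2},\\
Q[w]=\frac{a^2-\bar a^2}2+\frac{\bar a^2\bar b}b-\bar a\bar b-\big(w(s+h)-w(s)\big).
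\end{gathered}
\end{equation}
We write $\Lambda f(s)=\frac1\pi\,\mathrm{p.v.}\int_\R(f(s)-f(s+h))h^{-2}dh$ and $\jb\xi=\max\{1,|\xi|\}$. The notation $f\asymp g$ means $f\lesssim g\lesssim f$.

\subsection{Formulation in self-similar variables}
For curves that tend to infinity we use \eqref{eqw} and \eqref{eqQ} with $L=\infty$. Let $\tau=T-t$, $\beta\in\C$ and $\lambda>0$. The ansatz $X=\tau^\beta Z(4\pi\lambda s/\tau)$, with $Z'=e^W$, satisfies \eqref{eqw} if and only if
\begin{equation}\label{profile}
\xi W'(\xi)=\beta-1+\lambda\cS[W](\xi),\qquad\xi\in\R .
\end{equation}
Write $W=\ell+i\theta$, $\cS[W]=\cS_1+i\cS_2$ and $\beta=1+\frac{n+\sigma}2+i\omega$. Then \eqref{profile} is the real system
\begin{equation}\label{system}
\xi\ell'=\frac{n+\sigma}2+\lambda\cS_1,\qquad\xi\theta'=\omega+\lambda\cS_2 .
\end{equation}

\subsection{Main results}
\begin{theorem}[Self-similar profiles]\label{thmprofile}
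For every sufficiently large even integer $n$, there exist $\lambda>0$, $\beta\in\C$ with $\frac n2+1\le\Re\beta\le\frac n2+2$, and an odd real analytic curve $Z:\R\to\C$, with $Z'=e^W$, that solve \eqref{profile}. The curve is not a straight line, and
\begin{equation}\label{Zbounds}
|W'(\xi)|\le\frac C{\jb\xi},\qquad\sup_{[\xi,\xi']}|Z'|\le C\,\frac{|Z(\xi')-Z(\xi)|}{|\xi'-\xi|}.
\end{equation}
Moreover $Z(\xi)=c_\infty\xi^\beta(1+O(\xi^{-1}))$ as $\xi\to+\infty$, with $c_\infty\ne0$, and this expansion can be differentiated any number of times.
\end{theorem}

We fix one such profile in the next statement.

\begin{theorem}[Finite time blow-up]\label{thmblow}
Let $Y\in C^\infty(\T)$ with $\kappa(Y)<\infty$. There are $T,C_Y>0$ such that, for every sufficiently small $\epsilon>0$, there exists $X_0\in C^\infty(\T)$ with the following properties.\\
\textbf{1)} $X_0=Y$ outside $[-8\epsilon,8\epsilon]$, $\kappa(X_0)\le C_Y$, and
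\[
\|X_0'-Y'\|_{L^\infty}+\epsilon\|X_0''-Y''\|_{L^\infty}\le C_*|Y'(0)|,
\]
where $C_*$ depends only on the profile.\\
\textbf{2)} The solution of \eqref{peskin} with data $X_0$ has maximal existence time $T^*=\epsilon T$. As $\tau=T^*-t\to0$, it converges in $C^1(\T)$ to an injective map $X(T^*)$, and
\[
|X'(T^*,s)|\asymp|s|_\T^{\Re\beta-1},\qquad\kappa(X(t))\asymp\tau^{1-\Re\beta},\qquad
\max_s|\mathrm{curvature}(t,s)|\gtrsim\tau^{-\Re\beta}.
\]
Here the constants may depend on $\epsilon$ and $Y$.\\
\textbf{3)} For some $A_0\in\C\setminus\{0\}$, one has $\tau^{-\beta}\big(X(t,\tau\xi)-X(t,0)\big)\to A_0Z(4\pi\lambda\xi)$ in $C^1_{\rm loc}(\R)$.
\end{theorem}

\begin{corollary}\label{cordense}
Every smooth well-stretched curve is the limit in $H^{3/2}(\T)$, and hence in $\dot B^1_{\infty,\infty}$, of smooth well-stretched data whose maximal existence times are finite and tend to zero.
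\end{corollary}

By Theorem \ref{thmblow}, the lifespan has no lower bound in terms of $\|X_0'\|_{L^\infty}$ and $\kappa(X_0)$. So smallness cannot be dropped from either the local or the global theorem of \cite{CN}. By Corollary \ref{cordense} applied to the circle, neither threshold can be chosen independently of $\kappa(X_0)$. Our data are obtained by adjusting finitely many parameters, and we do not claim that the singularity is stable.

\section{Preliminaries}
We use the following local theory.

\begin{theorem}[\cite{MRS}]\label{local}
Let $X_0$ be smooth and well-stretched, and let $0<\gamma<1$. Then \eqref{peskin} has a unique maximal well-stretched solution $X\in C([0,T^*);C^{1,\gamma})$, and $X\in C^1((0,T^*);C^k)$ for every $k$. For $t_0<T^*$, the solution on $[0,t_0]$ exists for all smooth data near $X_0$ in $C^{1,\gamma}$, and it depends continuously on them in this norm. If $T^*<\infty$, then $\kappa(X(t))\|X'(t)\|_{C^\gamma}\to\infty$ as $t\to T^*$.
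\end{theorem}

In the next lemma $\osc$ is the oscillation on the interval between $s$ and $s+h$, and $DQ$ is the real linear differential of $Q$ with respect to $w$.

\begin{lemma}\label{lemQ}
Suppose that on this interval
\begin{equation}\label{chord}
\sup|X'|\le M_0|P/h| .
\end{equation}
There are $C,\varepsilon_0>0$, depending only on $M_0$, such that
\[
|w(s+h)-w(s)+Q[w]|\le C,\qquad|DQ[w]\phi|\le C\min\{1,\osc w\}\osc\phi .
\]
If $\|\phi\|_{L^\infty}\le\varepsilon_0$, then $w+\phi$ satisfies \eqref{chord} with constant $2M_0$, and
\[
|Q[w+\phi]-Q[w]-DQ[w]\phi|\le C(\osc\phi)^2 .
\]
\end{lemma}
\begin{proof}
We have $|a|,|b|\le M_0$, which gives the first bound. Since $P/h$ is the mean of $e^w$, replacing $w$ by $w+\phi$ multiplies $P$ by $1+O(M_0\|\phi\|_{L^\infty})$. It follows that $\log a$, $\log b$ and $Q$ have bounded first and second differentials on a ball of fixed radius about $w$ in $L^\infty$. They do not change when a constant is added to $w$. Finally $DQ[0]=0$, as one sees by expanding $Q$ at $a=b=1$ and using $w(s+h)-w(s)=\log(a/b)$. These facts give the remaining bounds.
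\end{proof}

The vertical segment of the profile will be described by the function
\[
G(y)=\tfrac12\big((1+y)\log(1+y)-(1-y)\log(1-y)\big),\qquad G'(y)=1+\tfrac12\log(1-y^2).
\]
By concavity, $G(y)\ge y\log2$ on $[0,1]$.

\begin{lemma}\label{lemy}
There is an odd injective $C^1$ function $y_0$ on the closed unit disk, holomorphic inside and real on $[-1,1]$, such that $y_0(1)=1$, $y_0'\ne0$ and $zy_0'=G(y_0)$. In particular,
\[
y_0'(1)=\log2,\qquad z(\log y_0')'=\tfrac12\log(1-y_0^2),\qquad|y_0(z)-y_0(z')|\asymp|z-z'| .
\]
There is $c'\in(0,\frac\pi2)$ such that $\arg(y_0(z)-1)\in[\frac\pi2-c',\pi]$ whenever $\Im z\ge0$, $z\ne1$.
\end{lemma}
The proof is in the appendix. We fix an angle $c\in(c',\frac\pi2)$.

\section{The main estimates}
\subsection{A class of holomorphic curves}
We will choose constants $K\gg1$, $N\gg1$, $\eta_0\ll1$ in this order, and then a large even integer $n$. Set
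\[
\eta_1=\eta_0e^{K\pi/2},\quad\delta=n^{-3/4},\quad\eta=n^{-1/2},\quad\rho=\delta^{1/n},\quad r_1=n^{2/n},\quad\zeta=\xi^n .
\]
In Sections 3 and 4, implicit constants never depend on $n$. They may depend on $K,N,\eta_0$ unless they are called absolute. The symbol $o(1)$ refers to $n\to\infty$. All estimates are uniform over the class $\cK$ defined below.

We work on the domain
\[
D=B\cup\Sigma\cup(-\Sigma),\qquad B=\{|\xi|\le\rho\},\qquad\Sigma=\{|\xi|\ge\rho,\ |\arg\xi|\le c/n\}.
\]
Let $D^+=D\cap\{\Im\xi\ge0\}$. The thin part of $D$ is
\[
D_0=\big\{|\Im\xi|\le\max\{\rho,|\xi|\}\sin(c/n)\big\}.
\]
Its lower boundary $\cC$, oriented from left to right, consists of two rays and a horizontal chord of $B$. We call a function \emph{symmetric} if it is continuous on $D$, holomorphic in the interior, even, and real on $\R$. Derivatives on $\partial D$ are understood as boundary values almost everywhere.

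On $D$ either $|\zeta|\le\delta$ or $|\arg\zeta|\le c$. Hence $|1+\zeta^2|\asymp\jb\zeta^2$, and the functions
\[
R=(1+\zeta^2)^{\frac1{2n}},\qquad F=\frac1{2R-1},\qquad\psi=\frac\pi2-\arctan\zeta,\qquad\chi=\cos^2\psi=\frac{\zeta^2}{1+\zeta^2}
\]
are symmetric. We have $R=\jb\xi(1+O(1/n))$ and
\begin{gather}
e^{\pm i\psi}=(\zeta\pm i)R^{-n},\qquad\xi\psi'=-\frac n2\sin2\psi,\qquad\xi F'=-F(1+F)\chi,\label{ids}\\
(1+F)\chi-1-F\cos2\psi=-(1-F)(1-\chi)=O\big(n^{-1}\jb\xi^{-1}\big).\label{ids2}
\end{gather}
Put $E=F^{1-n}/\zeta$, so that $\xi E'/E=(n-1)(1+F)\chi-n$. Fix an absolute constant $C_1$ with $|\xi E'/E|\le(C_1-1)n$.

Let $\cK$ be the set of pairs $(\ell,u)$ of symmetric functions satisfying the following conditions, where $0\le\vartheta\le\frac\pi2$.
\begin{itemize}
\item[(K1)] $|\xi\ell'-\frac n2(1+F)\chi|\le\frac n2\eta|1+F|$ on $D$.
\item[(K2)] The function $g(z)=\ell(\rho z)-\log y_0'(z)$ satisfies $g(1)=0$, $|g|\le\eta_0$ on $[0,1]$, and $|g(e^{i\vartheta})|\le\eta_0e^{K\vartheta}$.
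\item[(K3)] $\max\{|u|,|\xi u'|/(C_1n)\}$ is at most $\delta$ on $\Sigma$, and at most $\delta e^{K\vartheta}$ at $\xi=\rho e^{i\vartheta}$.
\end{itemize}
By symmetry and the maximum principle, $|g|\le\eta_1$ on the unit disk, and $|u|+|\xi u'|/n\lesssim\delta$ on $D$. The set $\cK$ is convex, and it is compact for locally uniform convergence on $D$. It is also nonempty. Indeed, let $p_0$ be an even real polynomial within $\eta_0/3$ of $\log y_0'$ on the unit disk. For large $n$ one can take $u=0$, $\ell(\rho)=\log\log2$ and $\xi\ell'=\frac n2(1+F)\chi+(1-\chi)\xi p_0'$.

To $(\ell,u)\in\cK$ we associate
\[
v=\int_0^\xi\frac{F'}Fu,\qquad\theta=\psi+u+v,\qquad Z_\pm=\int_0^\xi e^{\ell\pm i\theta},\qquad q_\pm=\frac{Z_\pm'}{Z_\pm},\qquad k=\frac n{2\xi-1}.
\]
On $\R$, the curve is $Z=Z_+=\overline{Z_-}$. The definitions and the Schwarz lemma give
\begin{equation}\label{basic}
\begin{gathered}
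|\ell'|+|\theta'|\lesssim n\jb\xi^{-1}\ \text{ and }\ |Z'_\pm|\asymp|e^\ell|\ \text{ on }D,\qquad|\ell'|\lesssim n\eta\ \text{ and }\ |v|\lesssim\delta^3\ \text{ on }B,\\
|\xi v'|\lesssim\delta\ \text{ and }\ |(u+v)(\xi)-(u+v)(\xi')|\lesssim\delta\big(1+\big|\log|\xi/\xi'|\big|\big)\ \text{ on }\Sigma .
\end{gathered}
\end{equation}

\begin{lemma}\label{lemZ}
\textbf{1)} For $\xi,\xi'\in B$ one has, with an absolute constant,
\[
Z_\pm(\xi')-Z_\pm(\xi)=\pm i\big(y_0(\xi'/\rho)-y_0(\xi/\rho)\big)(1+O(\eta_1)).
\]
\textbf{2)} On $\Sigma\cap\{|\zeta|\le n^3\}$ one has $Z_\pm'=(\log2+o(1))(\zeta\pm i)$.\\
\textbf{3)} On $\Sigma\cap\{|\xi|\ge r_1\}$ one has $|q_\pm/k-1|\le(1+o(1))\eta$ and $|\Im\ell|\le c+o(1)$.\\
\textbf{4)} On $D_0\cap\{|\xi|\le4\}$ one has $\pm\arg Z_\pm'\in[-c-o(1),\frac\pi2+o(1)]$.
\end{lemma}
\begin{proof}
\textbf{1)} On $B$ we have $Z'_\pm=\pm iy_0'(\xi/\rho)(1+O(\eta_1))$. Integrate along the segment and use that $y_0$ is bi-Lipschitz.

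\textbf{2)} Here $|\xi-1|\lesssim n^{-1}\log n$. By (K1) and \eqref{ids}, $e^\ell=(\log2+o(1))F^{-n/2}$. Moreover $F^{-n/2}R^{-n}=(1-(1-1/R)^2)^{n/2}=1+o(1)$ and $u+v=o(1)$.

\textbf{3)} For $|\zeta|\ge n$, (K1) and (K3) give $|\ell'\pm i\theta'-k|\le(1+o(1))\eta|k|$. So $U=Z'_\pm/k$ satisfies $|U'-Z_\pm'|\le(1+o(1))\eta|U'|$, and $\partial_r|U|=(1+o(1))|U'|$ along rays. By \textbf{2)}, $U$ and $Z_\pm$ are $O(1)$ at $|\zeta|=n$, while $|U|\gtrsim n$ for $|\zeta|\ge n^2$. Integration along rays gives $|U-Z_\pm|\le(1+o(1))\eta|U|$ there. The bound on $\Im\ell$ follows by integrating $|\xi\ell'|\le(1+o(1))n$ along circles.

\textbf{4)} On $D_0\cap B$ we have $\Im\ell=o(1)$ by \eqref{basic}, and $\theta=\frac\pi2+o(1)$. For $\rho\le|\xi|\le r_1$ use \textbf{2)}. For $r_1\le|\xi|\le4$ use \textbf{3)} and $\theta=o(1)$.
\end{proof}

\subsection{Estimate the chords}
Let $P_\pm=Z_\pm(\xi')-Z_\pm(\xi)$. Let $\dist$ be the path distance in $D$ for the length element $|e^\ell||d\xi|$. Note that $|e^\ell|\gtrsim1$, and that $r\partial_r\Re\ell\ge n/3$ where $|\zeta|\ge n$. Together with Lemma \ref{lemZ}, this gives
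\begin{equation}\label{growth}
|Z_\pm(\xi)|\lesssim\dist(0,\xi)\lesssim\Big(\frac{\max\{|\xi|,r_1\}}{|\xi'|}\Big)^{n/3}|Z_\pm(\xi')|\qquad\text{if }|\xi'|\ge\max\{|\xi|,r_1\}.
\end{equation}
We can therefore fix $L_0$, independent of $n$, such that
\[
|Z_\pm(\xi)|\le\tfrac12|Z_\pm(\xi')|\quad\text{for }|\xi'|\ge r_*(\xi):=e^{L_0/n}\max\{|\xi|,r_1\}.
\]
Observe that $r_*(\xi)=\jb\xi(1+O(n^{-1}\log n))$.

\begin{lemma}\label{lemchord}
One has $|P_\pm|\asymp\dist(\xi,\xi')$ if $\xi,\xi'\in D_0$, and also if $\xi\in D^+$ and $\xi'\in\cC$. In the second case,
\begin{equation}\label{Plower}
n|P_\pm|\gtrsim\jb\xi|e^{\ell(\xi)}|+\jb{\xi'}|e^{\ell(\xi')}| .
\end{equation}
\end{lemma}
\begin{proof}
The upper bound is clear. For the lower bound we use the Noshiro--Warschawski argument: if the argument of an integrand stays in a fixed interval of length less than $\pi$, then the integral is comparable in size to the integral of the modulus. By \eqref{growth} we may assume $|\xi'|\le r_*(\xi)$ and $|\xi|\le r_*(\xi')$.

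Let $\xi,\xi'\in D_0$. If both have modulus at most $4$, join them by the shortest Euclidean path in $D_0$. Its direction varies by $O(1/n)$, so Lemma \ref{lemZ} \textbf{4)} applies. Otherwise $|\xi'/\xi|=1+O(1/n)$. In this range of moduli $\theta$ is constant up to $o(1)$, so $\arg Z'_\pm$ varies by at most $2c+o(1)$. If the points lie in the same sector, integrate along the segment. If $\xi',-\xi\in\Sigma$, write $P_\pm=Z_\pm(\xi')+Z_\pm(-\xi)$. By Lemma \ref{lemZ} \textbf{3)}, the arguments of these two terms differ by at most $2c+o(1)$, and we conclude by \eqref{growth}.

Since $\cC\subset D_0$, it remains to consider $\xi\in B\cap D^+$ and $\xi'\in\cC$. If $\xi'\in B$, use Lemma \ref{lemZ} \textbf{1)}. Otherwise, by the symmetry $\xi\mapsto-\bar\xi$, we may assume that $\xi'$ is on the right ray, which starts at $\xi_c=\rho e^{-ic/n}$. We have $\arg(1-y_0(\xi_c/\rho))=\frac\pi2+o(1)$. So Lemmas \ref{lemy} and \ref{lemZ} give the following ranges for the arguments, up to errors $O(\eta_1)$ with an absolute constant:
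\[
\begin{array}{c|c|c}
&Z_\pm(\xi')-Z_\pm(\xi_c)&Z_\pm(\xi)-Z_\pm(\xi_c)\\\hline
+&[-c,\ \pi/2]&[\pi-c',\ 3\pi/2]\\
-&[-\pi/2,\ -c]&[-c',\ \pi/2]
\end{array}
\]
In each row the two cones are separated, because $c'<c<\frac\pi2$. For small $\eta_1$ we obtain $|P_\pm|\gtrsim\dist(\xi',\xi_c)+\dist(\xi_c,\xi)$.

Finally, $n|\xi-\xi'|\gtrsim\jb\xi+\jb{\xi'}$ for $\xi\in D^+$, $\xi'\in\cC$. Since $|\ell'|\lesssim n/\jb\xi$, this implies \eqref{Plower}.
\end{proof}

\subsection{Estimate the nonlocal term}
For $\xi\in D^+$ define
\[
\mathsf A_\pm=\int_\cC\frac{Z_\pm'(\xi')^2}{P_\pm^2}\,d\xi',\qquad
\mathsf B_\pm=\int_\cC\frac{Z_\mp'(\xi')^2P_\pm}{P_\mp^3}\,d\xi',
\]
and write $\mathsf A_+-\mathsf A_-=2i\gamma_0$, $\mathsf B_\pm=\gamma_1\pm i\gamma_2$. For real $\xi$, Lemma \ref{lemchord} shows that the integrand of $\cS[W](\xi)$ in \eqref{eqw} has only one singularity in $D_0$. There it equals $h^{-2}+W'(\xi)h^{-1}+O(1)$, with $h=\xi'-\xi$. Moving the contour to $\cC$ in $\cS[W]$ and in its conjugate, we get
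\begin{equation}\label{contour}
\cS_1=\gamma_1\cos2\theta+\gamma_2\sin2\theta-i\pi\ell',\qquad
\cS_2=\gamma_0+\gamma_2\cos2\theta-\gamma_1\sin2\theta-i\pi\theta' .
\end{equation}
These formulas continue $\cS_1,\cS_2$ to $D^+$. Both functions are real and even on $\R$, so they extend by reflection to even holomorphic functions in the interior of $D$.

\begin{proposition}\label{propS}
Let $I(\xi)=\int_{r_*(\xi)}^\infty|q_+(r)|^2dr$ and $\mathcal E=\jb\xi^{-1}n\log n$. On $D^+$,
\begin{equation}\label{AB}
\gamma_0=O(\mathcal E),\qquad\mathsf B_\pm=2Ie^{\pm2iv}+O(\mathcal E).
\end{equation}
Consequently, on $D$,
\begin{equation}\label{S12}
\cS_1=2I\cos2(\psi+u)+O(\mathcal E),\qquad\cS_2=-2I\sin2(\psi+u)+O(\mathcal E).
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1: the part $|\xi'|\le r_*$.} The integrands are $O(|e^{2\ell(\xi')}||P_+|^{-2})$. If $|\xi|\ge r_1$, the integral of $|e^{2\ell}|$ over this part of $\cC$ is $O(n^{-1}|\xi||e^{2\ell(\xi)}|)$. By \eqref{Plower}, the contribution is $O(n/|\xi|)$.

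If $|\xi|\le r_1$, use the variable $x=\Re(e^{-i(\pi/4-c/2)}P_+)$ on $\cC\cap\{|\xi'|\le4\}$. By Lemma \ref{lemZ} \textbf{4)} it is increasing, with $dx\asymp|e^\ell||d\xi'|$. By \eqref{Plower}, the contribution is at most a constant times
\[
n\int_{|\xi'|\le r_*}\frac{|e^\ell||d\xi'|}{|P_+|}\lesssim n\int_{|x|\lesssim n}\frac{dx}{|x|+1/n}\lesssim n\log n .
\]

\textbf{Step 2: the part $|\xi'|\ge r_*$.} We replace $P_\pm$ by $Z_\pm(\xi')$. By \eqref{growth}, the error is at most a constant times $\int_{r_*}^\infty n^2r^{-2}(r_*/r)^{n/3}dr\lesssim n/\jb\xi$. The new integrands $q_\pm^2$ and $q_\mp^2Z_\pm/Z_\mp$ are even, holomorphic and $O(n^2|\xi'|^{-2})$. So both rays can be moved to $[r_*,\infty)$, again with error $O(n/\jb\xi)$. On this half-line put $\alpha=\arg q_+$ and $\varphi=\theta-\alpha=\arg Z$. We obtain
\begin{equation}\label{ABreal}
\mathsf A_\pm=2\int_{r_*}^\infty|q_+|^2e^{\pm2i\alpha}dr+O(\mathcal E),\qquad
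\mathsf B_\pm=2\int_{r_*}^\infty|q_+|^2e^{\pm i(2\theta-4\alpha)}dr+O(\mathcal E).
\end{equation}

\textbf{Step 3: the phases.} We have
\[
|Z(r)|\sin\alpha(r)=\int_0^re^{\ell(r')}\sin\big(\theta(r)-\theta(r')\big)dr' .
\]
The part $(r')^n\le n$ is $O(1)=O(|Z(r)|/n)$. On the rest, $|\theta(r)-\theta(r')|\lesssim\delta(1+\log(r/r'))$ and $e^{\ell(r')}\le e^{\ell(r)}(r'/r)^{n/3}$. Thus $|\alpha|\lesssim\delta$.

Now expand the exponentials in \eqref{ABreal} to first order in $\alpha$ and $\theta-v(r_*)$, and replace $|q_+|^2$ by $k^2$ in the linear terms. The error is $O(n^2(\delta^2+\delta\eta)/\jb\xi)=O(\mathcal E)$. It remains to bound two linear terms. Since $\varphi'=|q_+|\sin\alpha$,
\[
\int_{r_*}^\infty k^2\alpha\,dr=\int_{r_*}^\infty k\varphi'\,dr+O(\mathcal E)=-\int_{r_*}^\infty k'\,\big(\varphi-\varphi(r_*)\big)dr+O(\mathcal E)=O(\mathcal E).
\]
Next, for $r\ge r_1$ we have $\psi=O(n^{-2})$ and $k^2=-\frac{n^2}2F'(1+O(n^{-4}))$. The definition of $v$ gives $(Fv)'=F'(u+v)$. Hence
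\[
\int_{r_*}^\infty k^2\big(\theta-v(r_*)\big)dr=-\frac{n^2}2\int_{r_*}^\infty F'\,\big(u+v-v(r_*)\big)dr+O(\mathcal E)=O(\mathcal E),
\]
because the last integral is zero. Finally $v(r_*)-v(\xi)=O(1/n)$ by \eqref{basic}. This proves \eqref{AB}, and \eqref{S12} follows from \eqref{contour} and \eqref{basic}.
\end{proof}

By Lemma \ref{lemZ}, $I(0)=(\frac12+o(1))n^2$. By \eqref{S12}, $\cS_1(0)=-2I(0)+O(n\log n)$. For $\sigma\in[0,2]$ we define $\lambda$ so that the first equation of \eqref{system} holds at the origin:
\begin{equation}\label{lambda}
\lambda=-\frac{n+\sigma}{2\cS_1(0)}=\frac{1+o(1)}{2n},\qquad2\lambda I(0)=\frac n2+O(\log n).
\end{equation}
The ratio $J=I(\xi)/I(0)$ equals $1$ for $|\xi|\le r_1$. Let $J_0$ be the same ratio with $k^2$ in place of $|q_+|^2$, so that $J_0=F(1+O(n^{-1}\log n))$. Split $I(0)$ into $I(\xi)$ and the remaining part. Each differs from the corresponding integral of $k^2$ by a relative error at most $(2+o(1))\eta$. Hence $|J-J_0|\le(4+o(1))\eta J_0(1-J_0)$. Since $4x(1-x)\le\frac34(1+x)$, we obtain
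\begin{equation}\label{J}
|J-F|\le\big(\tfrac34+o(1)\big)\eta|1+F|,\qquad|J-F|\lesssim\eta\jb\xi^{-1}.
\end{equation}

\subsection{Refined estimates on the circle}
On $B$ put
\[
H=\int_0^\rho e^\ell,\qquad y(\xi)=\frac1H\int_0^\xi e^\ell,\qquad p=\frac\pi2-\theta=\zeta-u+O(\delta^3).
\]
As in Lemma \ref{lemZ} \textbf{1)}, $1\mp y=(1\mp y_0(\xi/\rho))(1+O(\eta_1))$. Thus $\log(1-y^2)$ is holomorphic inside $B$, is even, and vanishes at $0$. With an absolute constant,
\begin{equation}\label{logy}
|\log(1-y^2)|\le C(1+|\log\sin\vartheta|)\qquad\text{at }\xi=\rho e^{i\vartheta},\ 0<\vartheta<\pi .
\end{equation}
We write $o_1(1)$ for a function of $\vartheta$ that tends to zero in $L^1(0,\pi)$.

\begin{lemma}\label{lemarc}
At $\xi=\rho e^{i\vartheta}$, $0<\vartheta<\pi$, one has $\lambda|\gamma_j'|\lesssim(\sin\vartheta+1/n)^{-1}$ for $j=0,1,2$, and
\begin{equation}\label{arc}
\frac{n+\sigma}2+\lambda\cS_1=\frac{n+\sigma}2-\lambda\gamma_1+o(1)=\frac12\log(1-y^2)+o_1(1).
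\end{equation}
\end{lemma}
\begin{proof}
Differentiating under the integral and using \eqref{Plower}, we get
\[
|\gamma_j'|\lesssim\int_\cC\frac{|e^{2\ell}||d\xi'|}{|P_+|^3}\lesssim n\int_\cC\frac{|e^\ell||d\xi'|}{|P_+|^2}.
\]
The part $|\xi'|\ge4$ is $O(1)$. On the rest use the variable $x$ from Step 1 above and $|P_+|\gtrsim|x|+\sin\vartheta+1/n$. This gives the first claim.

Next we compute $\lambda\mathsf B_\pm'$ for $\vartheta$ in a compact subset of $(0,\pi)$. Then $|P_\pm|\gtrsim1$, and the parts of $\cC$ where $|\xi'|^n\le\sqrt n$ or $|\xi'|^n\ge n^2$ contribute $o(1)$. On the rest of the right ray put $z=(\log2)(\xi')^{n+1}/(n+1)$. By Lemmas \ref{lemZ} and \ref{lemchord}, we have $|P_\pm|\asymp1+|z|$ and
\[
P_\pm=\big(z\pm iH(1-y(\xi))\big)(1+o(1)),\qquad\lambda Z_\mp'(\xi')^2d\xi'=\big(\tfrac12+o(1)\big)z\,dz .
\]
Also $Z_\pm'(\xi)=\pm iHy'(\xi)+o(1)$. With $z_0=\mp iH(1-y)$, this ray therefore contributes
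\[
\mp\frac{iHy'}2\int_0^\infty\frac{(z+z_0)+3(z-z_0)}{(z+z_0)^4}\,z\,dz+o(1)=\mp\frac{iHy'}{2z_0}+o(1)=\frac{y'}{2(1-y)}+o(1).
\]
The integrand has a rational primitive, so the direction of the ray of integration does not matter. In the same way the left ray contributes $-y'/(2(1+y))+o(1)$.

Thus the derivative of $\lambda\gamma_1+\frac12\log(1-y^2)$ tends to zero on compact subarcs, and it is $O(1/\sin\vartheta)$ on the whole arc. So this function equals a constant plus $o_1(1)$. On $B$, \eqref{AB} gives $\gamma_1=O(n^2)$ and $\gamma_2=O(n\log n)$. Since $p=O(\delta)$ and $\ell'=O(n\eta)$, \eqref{contour} yields $\lambda\cS_1=-\lambda\gamma_1+o(1)$. Finally, $\frac{n+\sigma}2+\lambda\cS_1-\frac12\log(1-y^2)$ is even and vanishes at $0$, so its mean over the semicircle is zero. This determines the constant and proves \eqref{arc}.
\end{proof}

\section{The fixed point map}
We now define a map $(\ell,u,\sigma)\mapsto(\tilde\ell,\tilde u)$ from $\cK\times[0,2]$ to $\cK$. Its fixed points solve \eqref{system} up to one scalar defect $d$.

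\subsection{The tension}
Define the symmetric function
\[
\tilde\ell(\xi)=\log\log2+\int_\rho^\xi\Big(\frac{n+\sigma}2+\lambda\cS_1\Big)\frac{d\xi'}{\xi'} .
\]

\begin{proposition}\label{propell}
If $K$ is large, $\eta_0$ is small depending on $K$, and $n$ is large, then $\tilde\ell$ satisfies {\rm(K1)} and {\rm(K2)}.
\end{proposition}
\begin{proof}
By \eqref{S12}, \eqref{lambda} and \eqref{ids2},
\[
\xi\tilde\ell'-\frac n2(1+F)\chi=\frac n2(J-F)\cos2\psi+O(n\delta).
\]
For $|\xi|\le r_1$ we have $J-F=O(n^{-1}\log n)$. For $|\xi|\ge r_1$ we have $\cos2\psi=1+o(1)$, and we use \eqref{J}. Since $\delta=o(\eta)$, (K1) follows.

For (K2), regard $y$ as a function of $z=\xi/\rho$, and let $\tilde g=\tilde\ell(\rho z)-\log y_0'$. By \eqref{arc}, Lemma \ref{lemy} and the maximum principle,
\[
\tilde g(z)=\frac12\int_1^z\log\frac{1-y^2}{1-y_0^2}\,\frac{dz'}{z'}+o(1)\qquad\text{for }|z|\le1 .
\]
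In the rest of this proof the constants are absolute. Put
\[
V(z)=\int_0^zg\,dy_0-y_0(z)\int_0^1g\,dy_0 .
\]
The functions $V$ and $y-y_0-V$ vanish at $\pm1$. Their derivatives are $O(\eta_1)$ and $O(\eta_1^2)$ respectively. Hence
\[
\frac12\log\frac{1-y^2}{1-y_0^2}=-\frac{y_0V}{1-y_0^2}+O(\eta_1^2|z|),
\]
where the factor $|z|$ comes from the Schwarz lemma. On $[0,1]$ we have $|V|\le2\eta_0y_0(1-y_0)$ and $dz/z=dy_0/G(y_0)$. There, up to an error $O(\eta_1^2)+o(1)$,
\[
|\tilde g|\le\frac{2\eta_0}{\log2}\int_0^1\frac{x\,dx}{1+x}=\frac{2(1-\log2)}{\log2}\,\eta_0<0.9\,\eta_0 .
\]
On the arc we have $|V(e^{i\vartheta})|\le C\vartheta\eta_0e^{K\vartheta}$. So $|\tilde g(e^{i\vartheta})|\le CK^{-1}\eta_0e^{K\vartheta}$, up to the same error. It suffices to take $K$ large and then $\eta_0e^{K\pi}$ small.
\end{proof}

\subsection{The angle}
The second equation of \eqref{system} is equivalent to
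\[
\xi(Eu)'=E(\omega+f),\qquad f:=\lambda\cS_2-\xi\psi'+n\big((1+F)\chi-1\big)u .
\]
By \eqref{S12}, \eqref{lambda}, \eqref{ids} and \eqref{ids2},
\[
f=\frac n2(1-J)\sin2\psi+n(F-J)u\cos2\psi+O(\jb\xi^{-1}\log n).
\]
The first term vanishes unless $|\zeta|\ge n^2$, and it is $O(n/|\zeta|)$. The second is controlled by \eqref{J}. Thus
\begin{equation}\label{fbound}
|f|\lesssim\jb\xi^{-1}\log n\qquad\text{on }D .
\end{equation}
On the upper semicircle we need more. Expanding \eqref{contour} in $p$ gives
\[
f=f_0+(n-2\lambda\gamma_1)p+i\pi\lambda p'+o(\delta),\qquad f_0=\lambda(\gamma_0-\gamma_2),
\]
since $n\delta^2\to0$. By \eqref{arc} and \eqref{lambda}, this becomes
\begin{equation}\label{farc}
f=f_0+\big(\log(1-y^2)-\sigma\big)p+\frac{i\pi}{2n}p'+\delta\,o_1(1).
\end{equation}
By \eqref{AB} and Lemma \ref{lemarc}, the supremum and the total variation of $f_0$ on the arc are $O(\log n)$. Also $E=\delta^{-1}e^{-in\vartheta}(1+O(\delta^2))$ there. An integration by parts gives
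\begin{equation}\label{osc}
\Big|\int_0^\vartheta Ef_0\,d\vartheta'\Big|\lesssim\frac{\log n}{n\delta}+\delta\log n=o(1).
\end{equation}
By (K3), \eqref{logy} and the Cauchy--Schwarz inequality, we conclude that
\begin{equation}\label{volterra}
\Big|\int_0^\vartheta Ef\,d\vartheta'\Big|\le C\int_0^\vartheta(1+|\log\vartheta'|)e^{K\vartheta'}d\vartheta'+o(1)\le C_2K^{-1/2}e^{K\vartheta}+o(1)
\end{equation}
for $0\le\vartheta\le\frac\pi2$, with absolute constants $C$ and $C_2$.

Since $E$ has a pole at the origin, the equation for $u$ has a solvability condition. We place the corresponding defect near $\pm i\rho$. Let $\varpi(\vartheta)=c_N\sin^{2N}\vartheta$, normalized by $\int_0^{\pi/2}\varpi=1$. Take $N$ so large that $\int_0^{\pi/2-1/K}\varpi\le e^{-K\pi/2}$. Then
\begin{equation}\label{peak}
e^{K\pi/2}\int_0^\vartheta\varpi\le3e^{K\vartheta}\qquad\text{for }0\le\vartheta\le\tfrac\pi2 .
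\end{equation}
The symmetric function
\[
\Pi=\frac{c_N\,\zeta}{1+\zeta^2}\Big(\frac{\xi/\rho-\rho/\xi}{2i}\Big)^{2N}
\]
satisfies $|\Pi|\lesssim\jb\xi^{-1}$ on $D$, and $E\Pi=\varpi(1+O(\delta^2))$ on the circle. Define real numbers $d$ and $\omega$ by
\begin{equation}\label{domega}
\Re\int_0^{\pi/2}E(f-d\Pi)\big|_{\xi=\rho e^{i\vartheta}}\,d\vartheta=0,\qquad\int_1^\infty E(\omega+f-d\Pi)\frac{dr}r=0,
\end{equation}
and set
\[
\tilde u(\xi)=\frac1{E(\xi)}\int_1^\xi E(\omega+f-d\Pi)\frac{d\xi'}{\xi'} .
\]
Near the origin $E$ is an odd function of $\zeta$, so $E/\xi$ has no residue. By symmetry, the first condition in \eqref{domega} then says that the whole integrand has no residue. Its primitive is therefore single valued and even, with a pole of order at most $n$. Hence $\tilde u$ is symmetric.

\begin{proposition}\label{propu}
If $K$ and then $n$ are large, $\tilde u$ satisfies {\rm(K3)}. Moreover $|\omega|+\sup_\Sigma|\tilde u|\lesssim n^{-1}\log n$.
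\end{proposition}
\begin{proof}
By \eqref{volterra}, $|d|\le C_2K^{-1/2}e^{K\pi/2}+o(1)$. So $f-d\Pi$ also satisfies \eqref{fbound}. For $r\ge1$ we have $E(r)\asymp r^{-1}(2-1/r)^n$. The substitution $x=1/r'$ gives
\[
\int_1^rE\frac{dr'}{r'}\lesssim\frac rnE(r),\qquad\int_1^rE\frac{dr'}{(r')^2}\lesssim\Big(\frac1n+\frac r{n^2}\Big)E(r),\qquad\int_1^\infty E\frac{dr'}{r'}\asymp\frac{2^n}n .
\]
These bounds imply $|\omega|\lesssim n^{-1}\log n$, and then $|\tilde u|\lesssim n^{-1}\log n$ on $[1,n]$. For $r\ge n$ we have $E\asymp2^n/r$, and we get the same bound by using \eqref{domega} to integrate from infinity. On $[\rho,1]$ it follows from $E\asymp r^{-n}$. It extends to $\Sigma$ by integration along circular arcs of angle at most $c/n$, on which $|E|$ changes by a bounded factor. Since $n^{-1}\log n=o(\delta)$, the bound on $\tilde u$ in (K3) holds on $\Sigma$.

On the circle, $E\tilde u$ is $o(1)$ at $\vartheta=0$, and $E\omega=o(1)$. So \eqref{volterra} and \eqref{peak} give
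\[
|E\tilde u|\le4C_2K^{-1/2}e^{K\vartheta}+o(1).
\]
Thus $|\tilde u|\le\delta e^{K\vartheta}$ if $K\ge64C_2^2$. The bounds on the derivative follow from $|\xi\tilde u'|\le(C_1-1)n|\tilde u|+O(\log n)$.
\end{proof}

\subsection{The sign of the defect}
\begin{lemma}\label{lemsign}
Let $N$ and then $n$ be large, and suppose $\tilde u=u$. Then $d>0$ if $\sigma=0$, and $d<0$ if $\sigma=2$.
\end{lemma}
\begin{proof}
On the circle put $m(\vartheta)=1-Eu$. Then $m(0)=1+o(1)$ and $Ep=m+o(1)$. By symmetry, $m(\frac\pi2)$ is real. The equation for $u$ gives $\xi p'=np+O(\log n)$, so that $\frac{i\pi}{2n}p'=\frac{i\pi}2e^{-i\vartheta}p+o(\delta)$. Since $\partial_\vartheta m=-iE(\omega+f-d\Pi)$, \eqref{farc} and \eqref{osc} yield
\[
m(\vartheta)=1+i\int_0^\vartheta(\mathfrak a\,m+d\,\varpi)\,d\vartheta'+o(1),\qquad\mathfrak a=\sigma-\log(1-y^2)-\frac{i\pi}2e^{-i\vartheta}.
\]
Let $\Theta(\vartheta)=\int_\vartheta^{\pi/2}\mathfrak a$. By Gronwall's inequality,
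\[
m(\tfrac\pi2)=e^{i\Theta(0)}+id\int_0^{\pi/2}e^{i\Theta}\varpi\,d\vartheta+o(1).
\]
By \eqref{logy}, $|\Theta(\vartheta)|\le C(\frac\pi2-\vartheta)$ with an absolute constant. So the last integral has real part at least $\frac12$ when $N$ is large. The mean value property and symmetry give $\int_0^{\pi/2}\log|1-y^2|\,d\vartheta=0$. Hence $\Re\Theta(0)=\frac\pi2(\sigma-1)$. Taking imaginary parts, we find
\[
d\,\Re\int_0^{\pi/2}e^{i\Theta}\varpi\,d\vartheta=e^{-\Im\Theta(0)}\cos\frac{\pi\sigma}2+o(1),
\]
which proves the lemma.
\end{proof}

\section{Proof of the main theorems}
\begin{proof}[Proof of Theorem \ref{thmprofile}]
By Propositions \ref{propell} and \ref{propu}, the map
\[
(\ell,u,\sigma)\longmapsto\big(\tilde\ell,\ \tilde u,\ \min\{2,\max\{0,\sigma+d\}\}\big)
\]
sends the compact convex set $\cK\times[0,2]$ into itself. We check that it is continuous. Along a convergent sequence, $\mathsf A_\pm$ and $\mathsf B_\pm$ converge by dominated convergence. So $\cS_1,\cS_2$ and $f$ converge boundedly in the interior of $D$, and $\lambda$ converges. Then $d$, which is a quotient of residues at $0$, converges, and so does $\omega$. Hence $\tilde\ell$ and $\tilde u$ converge on $(0,\infty)$. By compactness and the identity theorem, they converge in $\cK$.

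The Schauder--Tychonoff theorem gives a fixed point. If $d\ne0$ there, then either $\sigma=0$ and $d<0$, or $\sigma=2$ and $d>0$. Lemma \ref{lemsign} excludes both cases. So $d=0$, and \eqref{system} holds.

We now fix $n$ and let constants depend on it. By \eqref{S12}, $\xi W'=\beta-1+O(|\xi|^{-1})$ on $\Sigma$. Integrating twice gives the expansion of $Z$ on $\Sigma$, and Cauchy's estimates allow us to differentiate it. In particular $|e^\ell|\asymp\jb\xi^{\Re\beta-1}$ on $D$. Then \eqref{Zbounds} follows from \eqref{basic} and Lemma \ref{lemchord}. Finally, $\theta(0)$ is close to $\frac\pi2$ and $\theta(2)$ is close to $0$, so the curve is not a line.
\end{proof}

From now on we rescale $Z$ and its variable so that $4\pi\lambda=1$ and $c_\infty=1$. Let $[\,\cdot\,]$ denote the $\dot C^{2/3}(\R)$ seminorm. Let $\cB$ be the real Banach space of complex valued functions with finite seminorm, modulo constants, and let $\cB_0$ be the closure of $C_c^\infty$ in $\cB$. Fix an even cutoff $\varsigma\in C_c^\infty((-2,2);[0,1])$ with $\varsigma=1$ on $[-1,1]$.

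The linearization of \eqref{eqw} at the self-similar solution is $\partial_t\phi+\frac14\Lambda\phi=\cA_\tau\phi$, where
\[
\cA_\tau\phi(s)=\frac1{4\pi}\int_\R DQ[W(\cdot/\tau)]\phi\,\frac{dh}{h^2}.
\]
Lemma \ref{lemQ} and \eqref{Zbounds} give
\begin{equation}\label{Abound}
|\cA_\tau\phi(s)|\lesssim[\phi]\int_\R\min\Big\{1,\frac{|h|}{\tau+|s|}\Big\}\frac{dh}{|h|^{4/3}}\lesssim(\tau+|s|)^{-1/3}[\phi].
\end{equation}
The Poisson semigroup is a contraction on $L^\infty$ and on $\cB$, and
\begin{equation}\label{poisson}
\|e^{-t\Lambda/4}f\|_{\dot C^\gamma}\lesssim t^{-\gamma}\|f\|_{L^\infty},\qquad0<\gamma<1 .
\end{equation}
So the equation $\partial_t\Phi+\frac14\Lambda\Phi=\cA_{1-t}\Phi+f$ has a unique mild solution on $[0,\frac12]$ that is bounded in $\cB$, and $\sup_t[\Phi(t)]\lesssim[\Phi(0)]+\|f\|_{L^\infty}$. For $f=0$ define $\mathcal L\Phi(0)=\Phi(\frac12,\cdot/2)$.

\begin{lemma}\label{lemlinear}
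There is $\mu\in(\frac12,\frac23)$ such that $\cM=2^\mu\mathcal L$ has an invariant splitting $\cB=\cB_u\oplus\cB_s$ with the following properties.\\
\textbf{1)} $\dim\cB_u<\infty$, and the norms of $\cM^j|_{\cB_s}$ and $(\cM|_{\cB_u})^{-j}$ decay exponentially in $j$.\\
\textbf{2)} Let $\pi_u,\pi_s$ be the projections. There is a real linear map $x\mapsto\Xi_x$ from $\cB_u$ to $C_c^\infty(\R)$ with $\pi_u\Xi_x=x$ and $\int_\R Z'\Xi_x=0$.
\end{lemma}
\begin{proof}
The part of $\mathcal L$ given by the free evolution has norm at most $2^{-2/3}$ and preserves $\cB_0$. By \eqref{Abound} and \eqref{poisson}, the Duhamel part maps the unit ball to functions that are bounded in $C^{5/6}$ and tend to zero uniformly at infinity. By the Arzel\`a--Ascoli theorem and interpolation, it is a compact operator from $\cB$ to $\cB_0$. So the spectrum of the complexification of $\mathcal L$ in $\{|z|>2^{-2/3}\}$ consists of isolated eigenvalues of finite multiplicity. We choose $\mu$ so that none has modulus $2^{-\mu}$. This gives \textbf{1)}.

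The operator $\cM$ is a contraction on $\cB/\cB_0$. Writing $x=\cM^j\cM^{-j}x$, we see that $\cB_u\subset\cB_0$. The functional $\Xi\mapsto\int Z'\Xi$ is unbounded on $C_c^\infty$ for the norm of $\cB$, as translates of $\varsigma$ show. So its kernel is dense in $\cB_0$, and $\pi_u$ maps this kernel onto the finite dimensional space $\cB_u$. This gives \textbf{2)}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmblow}]
By the invariances we may assume $Y(0)=0$ and $Y'(0)=A:=2^{\Re\beta}$. We work with period $2L$, where $L=\pi/\epsilon$, and rescale at the end. In Steps 1--4, constants may depend on $Y$ and $Z$, but not on the small parameters $T$ and $\epsilon$. Let $\tau=T-t$.

\textbf{Step 1: an approximate solution.} Using polar coordinates, choose an odd curve $\Gamma$, smooth away from $0$, such that
\[
\Gamma(s)=s^\beta\ \text{ on }(0,2],\qquad\Gamma(s)=As\ \text{ on }[4,\infty),\qquad\frac d{ds}|\Gamma|>0\ \text{ on }(0,\infty).
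\]
It is injective. For $|s|\le L$ put
\[
X^a(t,s)=\Gamma(s)+\varsigma(s)\big(\tau^\beta Z(s/\tau)-\Gamma(s)\big)+\big(1-\varsigma(s/4)\big)\big(\epsilon^{-1}Y(\epsilon s)-As\big),
\]
and extend periodically. This curve is self-similar for $|s|\le1$, and it equals $\epsilon^{-1}Y(\epsilon s)$ for $8\le|s|\le L$. Let $w^a=\log\partial_sX^a$. By the expansion of $Z$, the derivatives $\partial_tw^a$, $\partial_sw^a$, $\partial_s^2w^a$ are bounded for $\frac14\le|s|\le L$.

Moreover $X^a$ satisfies \eqref{chord} for all $|h|\le L$, with a uniform $M_0$. For small $|h|$ this follows from \eqref{Zbounds} and the bound on $\partial_sw^a$. For large $|h|$ it holds because $\partial_sX^a$ and $X^a-\epsilon^{-1}Y(\epsilon\,\cdot)$ are bounded and $\kappa(Y)<\infty$. In the intermediate range, either $X^a=\epsilon^{-1}Y(\epsilon\,\cdot)$ on the interval, or the interval lies in a fixed compact set. On such a set $X^a$ converges uniformly to the injective curve $\Gamma$ as $T,\epsilon\to0$.

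It follows that
\[
\partial_tw^a-\frac1{4\pi}\cS[w^a]=O(1).
\]
Indeed, for $|s|\le\frac12$ the integrand in \eqref{eqQ} is that of the self-similar solution when $|h|\le\frac12$, and the tails are bounded by Lemma \ref{lemQ}. For $\frac12\le|s|\le L$ both terms are bounded.

\textbf{Step 2: the equation for the perturbation.} For $x$ in the closed unit ball of $\cB_u$, take
\[
X_0(s)=X^a(0,s)+T^{\beta+\mu}\int_{-\infty}^{s/T}Z'\,\Xi_x\,d\xi,\qquad|s|\le L .
\]
By Lemma \ref{lemlinear}, the correction is supported in $|s|\lesssim T$. Let $X$ be the solution given by Theorem \ref{local}, and write $X'=e^{w^a+\phi}$. Then $\phi$ is periodic, and $\phi(0,s)=\log(1+T^\mu\Xi_x(s/T))$ for $|s|\le L$.

Let $\phi_1=\varsigma\phi$, a compactly supported function on $\R$. Let $\phi_2$ be the periodic function equal to $(1-\varsigma)\phi$ on $[-L,L]$. Assume $\|\phi\|_{L^\infty}\le\varepsilon_0$. By Lemma \ref{lemQ}, the nonlinear remainder in \eqref{eqQ} is at most a constant times
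\[
\int_\R\min\{1,[\phi]^2|h|^{4/3}\}\frac{dh}{h^2}\lesssim[\phi]^{3/2}.
\]
The linear term $DQ[w^a]\phi$ agrees with $DQ[W(\cdot/\tau)]\phi_1$ when $|s|,|h|\le\frac12$. Outside this range, each of them contributes $O(1+[\phi])$ to the integral. The part $|h|\ge L$ of $\Lambda\phi$, and the commutators of $\Lambda$ with the cutoffs, are also $O(1+[\phi])$. Therefore, with $\mathcal R=1+[\phi]^{3/2}$,
\begin{equation}\label{eqphi}
\begin{gathered}
(\partial_t+\tfrac14\Lambda)\phi=\cA_\tau\phi_1+O(\mathcal R)\quad\text{on }[-L,L],\\
(\partial_t+\tfrac14\Lambda)\phi_1=\cA_\tau\phi_1+O(\mathcal R),\qquad(\partial_t+\tfrac14\Lambda)\phi_2=O(\mathcal R)\quad\text{on }\R .
\end{gathered}
\end{equation}

\textbf{Step 3: a priori estimates.} Put
\[
\tau_j=2^{-j}T,\qquad t_j=T-\tau_j,\qquad\Psi_j(\xi)=\tau_j^{-\mu}\phi_1(t_j,\tau_j\xi).
\]
Suppose that $X$ exists on $[0,t_j]$ and that $[\Psi_i]\le3$ for $i\le j$. We claim that, for $T$ small independently of $j$, $X$ exists on $[0,t_{j+1}]$ and
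\begin{equation}\label{apriori}
\|\phi(t)\|_{L^\infty}\lesssim T^\mu,\qquad[\phi(t)]\lesssim\tau^{\mu-2/3},\qquad[\Psi_{j+1}-\cM\Psi_j]\lesssim T^{\mu/2}.
\end{equation}
Assume as a bootstrap hypothesis that $\|\phi\|_{L^\infty}\le\varepsilon_0$ and $[\phi]\le M\tau^{\mu-2/3}$. Then $\mathcal R\le C_M\tau^{3\mu/2-1}$, and $|\cA_\tau\phi_1|\le C_M\tau^{\mu-1}$ by \eqref{Abound}. Since $\phi_2(0)=0$, \eqref{eqphi} and \eqref{poisson} give
\[
\|\phi(t)\|_{L^\infty}\le C_MT^\mu,\qquad[\phi_2(t)]\le C_M\int_0^t(t-t')^{-\frac23}(T-t')^{\frac{3\mu}2-1}dt'\le C_MT^{\frac{3\mu}2-\frac23}.
\]
Both exponents of $T$ are positive. On $[t_i,t_{i+1}]$ consider $\Phi(t',\xi)=\tau_i^{-\mu}\phi_1(t_i+\tau_it',\tau_i\xi)$. It solves the linear equation defining $\mathcal L$, with data $\Psi_i$ and a forcing term bounded by $C_M\tau_i^{\mu/2}$. Hence
\[
\tau^{2/3-\mu}[\phi_1]\le C+C_MT^{\mu/2},\qquad[\Psi_{i+1}-\cM\Psi_i]\le C_MT^{\mu/2},
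\]
with $C$ independent of $M$. Taking $M$ large and then $T$ small improves the hypothesis. By Lemma \ref{lemQ}, $X$ satisfies \eqref{chord} with constant $2M_0$. So $\kappa(X)\|X'\|_{C^{2/3}}$ stays bounded up to $t_{j+1}$, and Theorem \ref{local} proves the claim.

\textbf{Step 4: the choice of $x$.} Define
\[
e_j(x)=(\Psi_{j+1}-\cM\Psi_j)\prod_{i\le j}\varsigma([\Psi_i]),
\]
with the value zero as soon as one factor of the product vanishes. By Step 3, Theorem \ref{local} and induction, $e_j$ is well defined and continuous on the unit ball of $\cB_u$, and $[e_j]\lesssim T^{\mu/2}$. Also $\Psi_0=\Xi_x+O(T^\mu)$ in $\cB$. So the left side of
\[
\pi_u\Psi_0(x)+\sum_{i\ge0}\cM^{-i-1}\pi_ue_i(x)=0
\]
is continuous and equals $x+O(T^{\mu/2})$. By Brouwer's theorem this equation has a solution $x=O(T^{\mu/2})$. For this $x$, the sequence defined by $\hat\Psi_0=\Psi_0$ and $\hat\Psi_{j+1}=\cM\hat\Psi_j+e_j$ is
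\[
\hat\Psi_j=\cM^j\pi_s\Psi_0+\sum_{i<j}\cM^{j-i-1}\pi_se_i-\sum_{i\ge j}\cM^{j-i-1}\pi_ue_i .
\]
Thus $[\hat\Psi_j]\le CT^{\mu/2}\le1$ for all $j$. By induction all the cutoffs equal $1$ and $\Psi_j=\hat\Psi_j$. Hence $X$ exists on $[0,T)$ and satisfies \eqref{apriori} there.

\textbf{Step 5: conclusion.} We now fix $T$. The forcing in the equation for $\phi$ is $O(\tau^{\mu-1})$, which is integrable in time. So $\phi(t)$ converges uniformly as $t\to T$, and so does $X'$. By \eqref{complex}, \eqref{chord} and \eqref{apriori}, $\partial_tX=O_\epsilon(\tau^{-2/3})$. Therefore $X$ converges in $C^1$.

We have $|X'(t,s)|\asymp\min\{1,\tau+|s|\}^{\Re\beta-1}$ for $|s|\le L$, and \eqref{chord} holds up to $t=T$. Hence $X(T)$ is injective and $\kappa(X(t))\asymp\tau^{1-\Re\beta}$. In particular $T$ is the maximal existence time. Furthermore,
\[
\tau^{1-\beta}X'(t,\tau\xi)\to e^{\phi(T,0)}Z'(\xi)\qquad\text{locally uniformly}.
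\]
Since $Z$ is not a line, the tangent of $X(t)$ turns by a fixed angle on an arc of length $O(\tau^{\Re\beta})$. This gives the lower bound for the curvature.

So $\epsilon X(t/\epsilon,s/\epsilon)$ is a solution on $\T$ that satisfies \textbf{2)} and \textbf{3)}. This scaling preserves $\kappa$, and $T$ does not depend on $\epsilon$, so $\kappa(X_0)\le C_Y$. Before rescaling, and for small $\epsilon$, both $X_0$ and $\epsilon^{-1}Y(\epsilon\,\cdot)$ are bounded in $C^2([-8,8])$ by a constant depending only on the profile. This proves \textbf{1)}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cordense}]
Let $Y$ be smooth and well-stretched. Points have zero capacity in $H^{1/2}(\T)$. So there are smooth $\varphi_m:\T\to[0,1]$ with $\varphi_m(0)=1$ and $\|\varphi_m\|_{H^{1/2}}\to0$. Let $g_m$ be the diffeomorphism of $\T$ with $g_m(0)=0$ and $g_m'=c_m(1-(1-\frac1m)\varphi_m)$, where $c_m\to1$ is a normalizing constant. Then $Y_m=Y\circ g_m$ is smooth and well-stretched, and $Y_m'(0)\to0$. Since $g_m'\to1$ in $H^{1/2}$ and $Y'\circ g_m\to Y'$ in $H^1$, we have $Y_m\to Y$ in $H^{3/2}$.

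Apply Theorem \ref{thmblow} to $Y_m$, with $\epsilon$ so small that $T^*\le1/m$. The resulting data $X_{0,m}$ satisfy
\[
\|X_{0,m}-Y_m\|_{H^{3/2}}^2\lesssim\|X_{0,m}-Y_m\|_{H^1}\|X_{0,m}-Y_m\|_{H^2}\lesssim C_*^2|Y_m'(0)|^2\to0 .\qedhere
\]
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{lemy}]
Let $\mathcal Q$ be the closed first quadrant. The function $G$ is continuous on $\mathcal Q$, with boundary values taken from above. For $r=|y|>0$,
\[
\Re\frac{G(y)}y=1+\frac12\int_0^1\log|1-x^2y^2|\,dx\ge\frac{(r+1)\log(r+1)+(r-1)\log|r-1|}{2r}>0,
\]
where we used $|1-x^2y^2|\ge|1-x^2r^2|$. Define
\[
\mathcal H(y)=y\exp\int_1^y\Big(\frac1{G(x)}-\frac1x\Big)dx .
\]
It is $C^1$ on $\mathcal Q$, with $\mathcal H(1)=1$ and $\mathcal H'=\mathcal H/G\ne0$. As a function of $\log y$, which ranges over a strip, $\log\mathcal H$ has derivative $y/G$ with positive real part. Hence $\mathcal H$ is injective, and $|\mathcal H|$ increases along rays. Since $G(y)/y=\log|y|+O(1)$ for large $y$, we have $|\mathcal H(y)|\to\infty$ as $y\to\infty$.

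The map $\mathcal H$ sends $[0,1]$ onto itself and the positive imaginary axis onto itself, and $|\mathcal H|>1$ on $(1,\infty)$. So $\mathcal H(\partial\mathcal Q)$ does not meet the set $\{0<|z|\le1,\ 0<\arg z<\frac\pi2\}$. This set is connected and meets $\mathcal H(\mathcal Q)$ near $0$. As $\mathcal H$ is proper, and open in the interior of $\mathcal Q$, the set lies in the image of the interior.

Let $y_0=\mathcal H^{-1}$ on the closed quarter disk, and extend it by reflection in the two axes. Then $y_0$ is odd, injective and $C^1$, with $y_0'=G(y_0)/z\ne0$. Its difference quotient is continuous and nonzero on a compact set, which gives the bi-Lipschitz bound. Differentiating $zy_0'=G(y_0)$ gives the formula for $z(\log y_0')'$. Finally, $y_0$ maps the closed upper half disk into $\{\Im y>0\}\cup[-1,1]$, and $(y_0(z)-1)/(z-1)\to\log2$ as $z\to1$. By compactness, $\arg(y_0(z)-1)$ has a positive lower bound there. This gives $c'$.
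\end{proof}

\end{document}
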